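# The vanishing problem for the Nil groups of finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite group $G$, automorphism $\alpha$, integer $n$ and prime $p$, we decide whether the $p$-primary part of $NK_n(\mathbb ZG,\alpha)$ vanishes. In particular, for $G\neq1$ and $n\ge0$, the group $NK_n(\mathbb ZG)$ is zero if and only if $n\le 1$ and $|G|$ is square-free. We deduce which hyperbolic groups have finitely generated Whitehead group or $K$-theory. We also determine the primes at which each $K$-group of each sphere braid group has infinite torsion.

## 1. Introduction

For a ring $R$ with an automorphism $\alpha$, put
$$NK_n(R,\alpha)=\ker\big(K_n(R_\alpha[t])\to K_n(R)\big).$$
We omit $\alpha$ when it is the identity. The Farrell–Jones conjecture assembles the $K$-theory of an integral group ring from two kinds of pieces. The first are the $K$-groups of finite groups, which are finitely generated [Ku]. The second are the Nil groups $NK_n(\mathbb ZG,\alpha)$ of finite groups, which are either zero or infinitely generated [LPW].

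Guaschi, Juan-Pineda and Millán-López [GJM] carried out this assembly in low degrees for the braid group $B_4(S^2)$, using the Nil groups of $Q_8$. Nil groups are among the obstacles they list for more strings. The most basic question about these groups is when they vanish. We answer it completely.

### Previous results

The group $NK_n(\mathbb ZG,\alpha)$ is zero for $n<0$ [FJ], and it is $|G|$-primary torsion [KT]. Harmon [Ha] proved that $NK_0(\mathbb ZG)=NK_1(\mathbb ZG)=0$ when $|G|$ is square-free. There is a $p$-local version [HL] and a twisted version [JR].

Nonvanishing in degrees $\le1$ was proved by Martin [Ma] for certain abelian groups, by Weibel [W1] for $C_4$, $C_2^2$ and $D_4$, and in [GJM] for $Q_8$. Nicholson [Ni] recently completed the converse of Harmon's theorem for *abelian* groups. In higher degrees there are isolated calculations, such as $NK_2(\mathbb ZC_p)$.

Chinburg, Pappas and Taylor, with Morrow [CPT], recently proved that every $NK_n(\mathbb ZG,\alpha)$ has finite exponent. It is therefore a countable sum of copies of one finite group, which their results do not show to be nonzero.

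### New results

Put $\Gamma=G\rtimes_\alpha\mathbb Z$. If a Sylow $p$-subgroup $P$ of $G$ has order $p$, let $W=N_\Gamma(P)/P$, let $\theta:W\to\operatorname{Aut}(P)=\mathbb F_p^\times$ be the conjugation action, and put
$$e=\min_{\delta\in W}|\theta(C_W(\delta))|.$$
This integer divides $p-1$.

**Theorem A.** *Let $G$ be a finite group, $\alpha\in\operatorname{Aut}(G)$, $p$ a prime and $n\in\mathbb Z$. Then $NK_n(\mathbb ZG,\alpha)_{(p)}\ne0$ if and only if either*

1. *$p^2$ divides $|G|$ and $n\ge0$; or*
2. *$p$ divides $|G|$ exactly once and $n\ge 2e$.*

For example, $NK_n(\mathbb ZS_p)_{(p)}\neq0$ exactly when $n\ge2p-2$. If $\alpha=1$ then $e$ divides $\gcd(p-1,|G|)$, so $e=1$ when $p$ is the least prime dividing $|G|$. This gives the following.

**Corollary B.** *For a finite group $G\ne1$ and $n\geq0$, we have $NK_n(\mathbb ZG)=0$ if and only if $n\le1$ and $|G|$ is square-free.*

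The proof also bounds exponents from below.

**Theorem C.** *If $G$ has an element of order $p^m$ with $m\ge2$, and $r\ge 0$, then the exponents of $NK_{2r}(\mathbb ZG)$ and $NK_{2r+1}(\mathbb ZG)$ are divisible by $p^{(m-1)(r+1)-v_p(r!)}$.*

For $p\ge3+n/2$, the group $NK_n(\mathbb ZC_{p^m})$ is killed by $p^{(n+3)m+4}$ [CPT]. Theorem C shows that, for $m\geq 2$, the logarithm of this bound is correct up to a constant factor.

**Corollary D.** *Let $\Pi$ be a hyperbolic group, for example a virtually cyclic group.*

1. *$\operatorname{Wh}(\Pi)$ is finitely generated if and only if, for every prime $p$, every subgroup of order $p^2$ has finite centralizer. The same criterion holds for $K_0(\mathbb Z\Pi)$. If it fails, no $K_n(\mathbb Z\Pi)$ with $n\ge0$ is finitely generated.*
2. *All the groups $K_n(\mathbb Z\Pi)$ are finitely generated if and only if every nontrivial element of finite order has finite centralizer.*

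**Corollary E.** *Let $n\ge4$ and $i\ge0$. The $2$-primary torsion of $K_i(\mathbb Z[B_n(S^2)])$ is infinite. For odd $p$, put $q=p^2$ if $i\le1$ and $q=p$ if $i\ge2$. Then the $p$-primary torsion is infinite if and only if $q$ is a proper divisor of one of $n$, $n-1$, $n-2$.*

We do not determine the isomorphism types of the nonzero groups.

### Method

We twist the cyclotomic Frobenius by an indeterminate. This gives a "generic" topological cyclic homology $\mathcal T$, whose values are finitely generated modules over a discrete valuation ring (§2). If $\mathcal T$ distinguishes $\mathbb Z_pG$ from a hereditary order, then two consecutive Nil groups are nonzero (§3). We then exhibit the difference one conjugacy class at a time (§§4–6).

The classification of finite simple groups enters only through [FJL]. It is needed only when the Sylow $p$-subgroup is nonabelian of exponent $p$ and $n\ge2p$.

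## 2. Generic topological cyclic homology

Fix $p$. Spectra other than $K$-theory, and their tensor products and colimits, are implicitly $p$-completed. A cyclotomic spectrum is a bounded below spectrum $X$ with an action of the circle $\mathbb T$ and an equivariant map $\varphi:X\to X^{tC_p}$ [NS]. It has *finite type* if its homotopy groups are finitely generated over $\mathbb Z_p$. We use four standard facts.

**(T1)** $TC$ is exact, lowers connectivity by at most one, and preserves colimits of uniformly bounded below diagrams [CMM, §2].

**(T2)** Suppose $\varphi$ lifts equivariantly to $X\to X^{hC_p}$, with underlying endomorphism $\psi$ of $X$. Then there is a natural map $TC(X)\to\Sigma X_{h\mathbb T}$ whose fibre is the fibre of $1-\psi$ ([BHM], [NS, IV.3.4]). In particular, $TC(X)\simeq\Sigma X_{h\mathbb T}$ if $\varphi=0$.

**(T3)** $THH(R[G])\simeq THH(R)\otimes\Sigma^\infty_+\mathcal LBG$. The free loop space $\mathcal LBG$ has the Frobenius lift given by taking $p$-th powers of loops [NS, IV.3].

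**(T4)** The order of $\pi_n(TC(B)/p)$ is bounded in terms of $p$ alone in two cases: when $B$ is a finite field of characteristic $p$, and when $n$ is even and $B$ is the ring of integers of a finite extension $F/\mathbb Q_p$. Indeed, $TC(B)$ differs from $p$-adic $K$-theory only by $\mathbb Z_p$ in degree $-1$ [HM]. The even mod $p$ $K$-groups of $F$ are built from $H^0(F,\mu_p^{\otimes i})$ and $H^2(F,\mu_p^{\otimes (i+1)})$, each of order at most $p$ [W2, VI].

Let $\mathbb S[V]=\Sigma^\infty_+\mathbb N$. For a connective $\mathbb S[V]$-module $N$, let $\mathbb T$ act trivially on $N$, and give $X\otimes N$ the Frobenius
$$X\otimes N\xrightarrow{\varphi\otimes V}X^{tC_p}\otimes N\longrightarrow(X\otimes N)^{tC_p}.$$
Let $\mathbb S(V)$ be obtained from $\mathbb S[V]$ by inverting all polynomials that are nonzero mod $p$. Define
$$M(X)=TC(X\otimes\mathbb S[V]),\qquad \mathcal T(X)=TC(X\otimes\mathbb S(V)).$$
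For a ring $B$, write $\mathcal T(B)=\mathcal T(THH(B))$.

The groups $\pi_nM(X)$ are modules over $\mathbb Z_p\langle V\rangle=\mathbb Z[V]^\wedge_p$. The groups $\mathcal T_n(X)$ are modules over $\Lambda=\pi_0\mathbb S(V)$. This is a complete discrete valuation ring with uniformizer $p$ and residue field $\mathbb F_p(V)$, and it is flat over $\mathbb Z_p\langle V\rangle$.

By (T1), both functors preserve uniformly bounded below colimits, and
$$TC(X\otimes N)\simeq M(X)\otimes_{\mathbb S[V]}N.\tag{1}$$
In particular, $M(X)/V\simeq\Sigma X_{h\mathbb T}$ and $M(X)/(V-1)\simeq TC(X)$.

**Lemma 2.1.** *Let $X$ have finite type.*

(a) *$\pi_nM(X)$ is finitely generated over $\mathbb Z_p\langle V\rangle$. Hence $\mathcal T_n(X)=\Lambda\otimes_{\mathbb Z_p\langle V\rangle}\pi_nM(X)$, and $TC_n(X)$ is finitely generated over $\mathbb Z_p$.*

(b) *Suppose $\pi_iX$ is finite for $i\ne0$. Then the $\Lambda$-rank of $\mathcal T_n(X)$ is $\operatorname{rank}_{\mathbb Z_p}\pi_0X$ for odd $n>0$, and is zero otherwise.*

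(c) *If $X$ has a Frobenius lift, then naturally $\mathcal T_n(X)\cong\Lambda\otimes_{\mathbb Z_p}\pi_{n-1}(X_{h\mathbb T})$.*

*Proof.* (a) Put $Y=M(X)/p$, and regard it as a module over the uncompleted $\mathbb S[V]$. By (1), $Y\otimes_{\mathbb S[V]}N\simeq TC((X/p)\otimes N)$. This functor of connective modules $N$ preserves products. Indeed, $X/p$ has finite skeleta, and the homotopy orbits and fixed points defining $TC$ preserve uniformly bounded below products.

Let $\pi$ be the lowest homotopy group of $Y$. Then $\pi\otimes_{\mathbb Z[V]}\mathbb Z[V]^I\to\pi^I$ is onto for every set $I$, so $\pi$ is finitely generated. Kill $\pi$ by attaching finitely many free cells, which preserves the product property, and continue. Thus $Y$ has finitely many cells in each dimension.

Since $\mathbb Z[V]$ is noetherian, all $\pi_nY$ are finitely generated. So are their submodules $\pi_nM(X)/p$. The derived Nakayama lemma now gives (a).

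(b) Localize $\mathbb Z_p\langle V\rangle$ at the prime $(V)$. This gives a discrete valuation ring with residue field $\mathbb Q_p$. The localizations $M_n$ of $\pi_nM(X)$ fit into exact sequences
$$0\to M_n/V\to\pi_{n-1}(X_{h\mathbb T})[1/p]\to\ker(V|M_{n-1})\to0.$$
The middle term is $\pi_0X[1/p]$ for odd $n>0$, and is zero otherwise. In the latter case $M_n=0$ and $M_{n-1}$ is free. The rank formula follows.

(c) Apply (T2) to $X\otimes\mathbb S(V)$. The map $1-V\psi$ is an equivalence mod $p$. Indeed, the groups $\pi_n(X/p)$ are finite, and $\det(1-V\psi)\neq0$ for any endomorphism $\psi$ of a finite $\mathbb F_p$-vector space. ∎

**Lemma 2.2.** *If $B$ is a finite semisimple $\mathbb F_p$-algebra, then $\mathcal T(B)=0$. If $B$ is a finite product of matrix rings over rings of integers of finite extensions of $\mathbb Q_p$, then $\mathcal T_n(B)$ is zero for even $n$ and free for odd $n$.*

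*Proof.* By Morita invariance and Lemma 2.1(a), it suffices to prove that $\pi_n(\mathcal T(B)/p)=0$ for $B$ and $n$ as in (T4).

Fix a prime $\ell\ne p$, and let $C$ be cyclic of order $\ell^k$. Each positive power of $p$ topologically generates an open subgroup of $\mathbb Z_\ell^\times$. Hence $B[C]$ is a product of $O(k)$ rings of the same kind as $B$, whereas the order $f$ of $p$ modulo $\ell^k$ grows exponentially with $k$.

By (T3), $THH(B[C])\simeq THH(B)\otimes\mathbb S[C]$, where $V$ acts by $c\mapsto c^p$. The module $\mathbb S[C]$ has $\mathbb S[V]/(V^f-1)$ as a summand. Put $\pi=\pi_n(M(THH(B))/p)$. By (1), $\pi/(V^f-1)$ embeds in $\pi_n(TC(B[C])/p)$, which has length $O(k)$ by (T4).

If $\pi$ were infinite, it would surject onto $\mathbb F_p[V]$, and this length would be at least $f$. So $\pi$ is finite, and its localization $\pi_n(\mathcal T(B)/p)$ is zero. ∎

An *order* means a $\mathbb Z_p$-order in a finite-dimensional semisimple $\mathbb Q_p$-algebra. Let $A$ be an order and $\mathfrak M$ a hereditary order. An $(A,\mathfrak M)$-bimodule $Q$ that is finitely generated over $\mathbb Z_p$ gives a functor on perfect complexes. It therefore induces a map $Q_*:\mathcal T_*(A)\to\mathcal T_*(\mathfrak M)$, which is additive in exact sequences.

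**Lemma 2.3.** *$Q_*$ depends only on the bimodule $Q[1/p]$.*

*Proof.* By additivity it suffices to show that $Q_*=0$ for finite $Q$, and we may assume $Q\operatorname{rad}\mathfrak M=0$. Then $Q_*$ factors through $\mathcal T_*(\mathfrak M/\operatorname{rad}\mathfrak M)=0$. ∎

For a finite group $G$ and a hereditary order $\mathbb Z_pG\subseteq\mathfrak M\subset\mathbb Q_pG$, let $U_n(G)$ be the $n$-th homotopy group of the fibre of $\mathcal T(\mathbb Z_pG)\to\mathcal T(\mathfrak M)$. There is an exact sequence
$$\mathcal T_{n+1}(\mathbb Z_pG)\to\mathcal T_{n+1}(\mathfrak M)\to U_n(G)\to\mathcal T_n(\mathbb Z_pG)\to\mathcal T_n(\mathfrak M).\tag{2}$$
Our nonvanishing results for $U_n(G)$ will hold for every choice of $\mathfrak M$.

The spectrum $THH$ of an order has finite type. After inverting $p$, it is the Hochschild homology of the ambient $\mathbb Q_p$-algebra. Hence Lemma 2.1 shows that $U_n(G)$ has finite length over $\Lambda$.

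## 3. From $\mathcal T$ to Nil groups

Let $A=\mathbb Z_pG$. Starting from $A$, repeatedly replace an order $B$ by $\{x:x\operatorname{rad}B\subseteq\operatorname{rad}B\}$. This process stops at a hereditary order $\mathfrak M$ [Re, §39], which is $\alpha$-invariant. At each step $\operatorname{rad}B$ is a topologically nilpotent left ideal of the next order, so $\operatorname{rad}A\subseteq\operatorname{rad}\mathfrak M$. We obtain an $\alpha$-equivariant square
$$\square\;=\;\begin{matrix}A&\to&\mathfrak M\\ \downarrow&&\downarrow\\ A/\operatorname{rad}A&\to&\mathfrak M/\operatorname{rad}\mathfrak M.\end{matrix}$$
For an abelian group $L$ with a homomorphism $L\to\langle\alpha\rangle$, let $X(L)$ be the total fibre of $THH(\square\rtimes L)$.

**Lemma 3.1.** *We have $NK_n(\mathbb ZG,\alpha)_{(p)}\cong NK_n(A,\alpha)$. The group $TC_n(X(\mathbb Z))$ is the sum of two copies of this group and a finite group.*

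*Proof.* Choose $I=p^k\mathfrak M\subseteq\operatorname{rad}A$. The square $\square\rtimes L$ is obtained from the Milnor square of the common ideal $I\rtimes L$ by dividing its lower rings by nilpotent ideals. By [LT, Theorems B–D], the total fibre of $K(\square\rtimes L)$ has homotopy groups of finite $p$-power exponent, and the trace identifies it with $TC(X(L))$.

The three corners other than $A$ are regular. So the twisted Bass–Heller–Swan decomposition [LS] gives
$$TC(X(\mathbb Z))\simeq TC(X(0))_{h\mathbb Z}\oplus NK(A,\alpha)\oplus NK(A,\alpha^{-1}).$$
The first summand has finite homotopy groups, by Lemma 2.1(a). The anti-involution of the group ring identifies the other two.

Finally, $\mathbb QG$ and the rings $\mathbb Q_\ell G$ are regular. Localization therefore gives $NK_n(\mathbb ZG,\alpha)\cong\bigoplus_\ell NK_n(\mathbb Z_\ell G,\alpha)$, and we have just seen that the $\ell$-th summand is $\ell$-primary. ∎

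Write $\langle\alpha\rangle=\mathbb Z/d\times\mathbb Z/p^a$, with $p\nmid d$ and $\alpha=(1,1)$. Put $\tilde G=G\rtimes\mathbb Z/d$. Define $U_*(\tilde G)$ using $\mathfrak M\rtimes\mathbb Z/d$, which is hereditary because $d$ is invertible.

**Proposition 3.2.** *If $U_n(\tilde G)\ne0$, then $NK_n(A,\alpha)$ and $NK_{n+1}(A,\alpha)$ are both nonzero. If $\alpha=1$ and $p^cU_n(G)\neq0$, then neither group is killed by $p^c$.*

*Proof.* Let $\tilde X=X(\mathbb Z/d)$, with its action of $\mathbb Z/p^a$. By Lemma 2.2, $\mathcal T_n(\tilde X)=U_n(\tilde G)$. Letting $\mathbb Z$ act through $\mathbb Z/p^a$, we get exact sequences
$$0\to U_n(\tilde G)_{\mathbb Z}\to\mathcal T_n(\tilde X_{h\mathbb Z})\to U_{n-1}(\tilde G)^{\mathbb Z}\to0.$$
A finite $p$-group acting on a nonzero $\Lambda$-module of finite length has nonzero invariants and coinvariants. By Lemma 3.1, it therefore suffices to prove the following for all $n$ and $c\geq 0$:

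$(*)$ If $p^c\,\mathcal T_n(\tilde X_{h\mathbb Z})\ne0$, then $p^c\,TC_n(X(\mathbb Z))$ is infinite.

*Step 1: replacing $\mathbb Z$ by a finite quotient.* For a $\mathbb Z/p^a$-module $J$ of finite $p$-power exponent, the map $H_*(\mathbb Z;J)\to\{H_*(\mathbb Z/p^s;J)\}_{s\ge a}$ is a pro-isomorphism. Indeed, the norm vanishes for large $s$, and in degrees $2i$ and $2i+1$ the transition maps are induced by multiplication by $p^i$.

By induction on the Postnikov tower, the same holds for the homotopy orbits of $\mathcal T(\tilde X)$. So we may fix $s\ge a$ such that
$$\mathcal T_n(\tilde X_{h\mathbb Z})\to\mathcal T_n(\tilde X_{h\mathbb Z/p^s})\quad\text{is injective.}\tag{3}$$

*Step 2: gradings.* Total degree in the cyclic bar construction gives a natural decomposition $X(L)=\bigoplus_{\ell\in L}X(L)_\ell$, and the Frobenius multiplies degrees by $p$ (cf. [AMMN, Appendix A]). For each corner $B$ of $\square$, the degree $\ell$ part of $THH(B\rtimes L)$ has underlying spectrum $THH(B;B_\ell)_{hL}$, where $B_\ell$ is the bimodule twisted by $\ell$. Put
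$$E(L,\ell)=TC\Big(\bigoplus_{k\ge0}X(L)_{p^k\ell}\Big).$$
The sum is external, and the Frobenius takes the $k$-th term to the $(k+1)$-st. This construction is functorial in pairs $(L,\ell)$ over $\langle\alpha\rangle$. Shifting $k$ gives a natural map $V:E(L,p\ell)\to E(L,\ell)$.

Let $L'$ be $\mathbb Z$ or $\mathbb Z/p^s$. Assembly identifies the cyclotomic spectrum $\tilde X_{hL'}$ with the part of $X(\mathbb Z/d\times L')$ in degrees $(*,0)$. Since $p$ is invertible mod $d$, we obtain
$$M(\tilde X_{hL'})\simeq\bigoplus_{j\in\mathbb Z/d}E(\mathbb Z/d\times L',(j,0)),\tag{4}$$
compatibly with $V$.

The module $\mathcal T_n(\tilde X_{h\mathbb Z})$ is torsion. By flatness, it is generated by the $p$-power torsion of $\pi_nM(\tilde X_{h\mathbb Z})$. So under the hypothesis of $(*)$ there are $j$ and a $p$-power torsion class
$$z\in\pi_nE(\mathbb Z/d\times\mathbb Z,(j,0))$$
such that $p^cz$ is nonzero in $\mathcal T_n(\tilde X_{h\mathbb Z})$. Let $\bar z$ be the image of $z$ in $\pi_nM(\tilde X_{h\mathbb Z/p^s})$. By (3), the classes $p^cV^i\bar z$ are pairwise distinct, because $V^i-V^{i'}$ is a unit of $\Lambda$ for $i\ne i'$.

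*Step 3: lifting to $L=\mathbb Z$.* Choose $f\ge1$ with $q=p^f\equiv1\pmod d$. Choose a positive integer $\ell\equiv j\pmod d$ divisible by $p^s$. The kernel of $\mathbb Z[1/p]\to\mathbb Z/d$ has trivial reduced mod $p$ homology. Hence
$$E(\mathbb Z/d\times\mathbb Z,(j,0))\simeq E(\mathbb Z[1/p]\times\mathbb Z,(\ell,0))\simeq\operatorname{colim}_kE(q^{-k}\mathbb Z\times\mathbb Z,(\ell,0)).$$
The torsion class $z$ is the Bockstein of a class with finite coefficients. Homotopy with finite coefficients commutes with this completed colimit. So $z$ lifts to a $p$-power torsion class $z'$ at some stage $k$.

Choose an integer $b$ with $b\equiv0\pmod d$ and $b\equiv1\pmod{p^s}$. For $i\ge k+s$, define
$$\rho_i:q^{-k}\mathbb Z\times\mathbb Z\to\mathbb Z,\qquad\rho_i(u,v)=q^iu+bv.$$
This map commutes with the projections to $\mathbb Z/d\times\mathbb Z/p^s$. Thus the torsion class
$$z_i=V^{fi}\rho_{i*}(z')\in\pi_nE(\mathbb Z,\ell)$$
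projects to $V^{fi}\bar z$. The classes $p^cz_i$ are therefore pairwise distinct.

Write $\ell=p^hm$ with $p\nmid m$. Then $E(\mathbb Z,m)$ is a summand of $TC(X(\mathbb Z))$. The cofibre of $V^h:E(\mathbb Z,\ell)\to E(\mathbb Z,m)$ is $TC$ of a spectrum of finite type. By Lemma 2.1(a), the kernel of $\pi_n(V^h)$ has finite torsion subgroup. So the classes $p^cz_i$ have infinitely many distinct images in $TC_n(X(\mathbb Z))$. This proves $(*)$. ∎

## 4. Conjugacy classes and the group of order $p$

For $x$ in a finite group $H$, let $\mathcal L_xBH\simeq BC_H(x)$ be the corresponding component of $\mathcal LBH$. Suppose that $x$ is not a $p$-th power in $H$. Collapsing all the other components then gives a quotient with zero Frobenius lift. By (T3) and Lemma 2.1(c), we get a map
$$\tau_x:\mathcal T_{n+1}(\mathbb Z_pH)\to\Lambda\otimes\pi_n\big(THH(\mathbb Z_p)\otimes\mathcal L_xBH_+\big)_{h\mathbb T}.$$
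Let $\bar\tau_x$ be its composite with the map to $H_n((\mathcal L_xBH)_{h\mathbb T};\Lambda)$ induced by $THH(\mathbb Z_p)\to\mathbb Z_p$. For a homomorphism $f:H'\to H$, the construction gives
$$\tau_x\circ f_*=\sum_{[x']\,:\,f(x')\sim x}f_*\circ\tau_{x'},\tag{5}$$
and likewise for $\bar\tau$. If $H=\langle x\rangle$, then $(\mathcal L_xBH)_{h\mathbb T}=B(\mathbb R/|H|\mathbb Z)\simeq\mathbb{CP}^\infty$.

Now let $P$ have order $p$, let $C$ have order prime to $p$, and put $R=\mathbb Z_pC$. This is a product of matrix rings over unramified extensions of $\mathbb Z_p$. Let $x$ run over the conjugacy classes of $P\times C$ of order divisible by $p$. Put
$$\Theta=THH(\mathbb Z_p)_{h\tilde{\mathbb T}},$$
where $\tilde{\mathbb T}=\mathbb R/p\mathbb Z$ is the $p$-fold cover of $\mathbb T$. Separating these classes from the others gives a cofibre sequence
$$\mathcal T(R)\otimes BP_+\longrightarrow\mathcal T(R[P])\xrightarrow{(\tau_x)}\bigoplus_x\Sigma\Theta\otimes\mathbb S(V).\tag{6}$$

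**Lemma 4.1.**

(a) *The map $(\tau_x)$ is onto in even degrees, and $\pi_{2r-1}\Theta\neq0$ for $r\ge p$.*

(b) *The image of $(\bar\tau_x)$ on $\mathcal T_{2r+1}(R[P])$ contains $r!\bigoplus_xH_{2r}(\mathbb{CP}^\infty;\Lambda)$.*

(c) *For $r<p$, the first map of (6) is injective on $\pi_{2r}$.*

(d) *If $P\times C\le G$ and $\mathfrak M\supseteq\mathbb Z_pG$ is hereditary, then $\mathcal T_{2r}(R[P])\to\mathcal T_{2r}(\mathfrak M)$ is zero.*

*Proof.* (a) By Lemma 2.2, $\mathcal T_*(R)$ is free and lies in odd degrees. The reduced integral homology of $P$ also lies in odd degrees. Hence the odd homotopy of $\mathcal T(R)\otimes BP_+$ is just $\mathcal T_*(R)$. This injects into $\mathcal T_*(R[P])$, by the augmentation. Surjectivity follows from (6).

Let $F=\tau_{\ge1}THH(\mathbb Z_p)$. By Bökstedt's calculation, $F$ has only odd homotopy groups, the first being $\mathbb F_p$ in degree $2p-1$. The first equivariant $k$-invariant of $THH(\mathbb Z_p)$ lies in $H^{2p}(H\mathbb Z_p\otimes B\mathbb T_+;\mathbb F_p)$. It vanishes nonequivariantly, since $THH(\mathbb Z_p)\to\mathbb Z_p$ has a section.

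The map $B\tilde{\mathbb T}\to B\mathbb T$ is zero on reduced mod $p$ cohomology. So this $k$-invariant vanishes $\tilde{\mathbb T}$-equivariantly. Thus the truncation $F\to\Sigma^{2p-1}\mathbb F_p$ extends $\tilde{\mathbb T}$-equivariantly over $THH(\mathbb Z_p)$.

The homotopy orbit spectral sequence of $F$ collapses by parity. Hence
$$\pi_{2r-1}F_{h\tilde{\mathbb T}}\to H_{2r-2p}(\mathbb{CP}^\infty;\mathbb F_p)$$
is onto. This map factors through $\pi_{2r-1}\Theta$, which is therefore nonzero for $r\ge p$.

(b) Consider the analogue of (6) with $\mathbb S$ in place of $\mathbb Z_p$. By Lemma 2.1(c), it is short exact on homotopy groups. So the image of $(\bar\tau_x)$ contains the stable Hurewicz image in each summand. The $r$-th Pontryagin power of a generator of $\pi_2\mathbb{CP}^\infty$ maps to $r!$ times a generator of $H_{2r}$.

(c) For $r<p$ we have $\pi_{2r}\Theta=H_{2r}(\mathbb{CP}^\infty;\mathbb Z_p)$, and $r!$ is a unit. By (b), $(\tau_x)$ is onto in degree $2r+1$.

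(d) The order $\mathfrak N=R\times (R\otimes\mathbb Z_p[\zeta_p])$ contains $R[P]$. By Lemma 2.3, we may replace the $(R[P],\mathfrak M)$-bimodule $\mathfrak M$ by $\mathfrak N\mathfrak M$. The map then factors through $\mathcal T_{2r}(\mathfrak N)$, which is zero by Lemma 2.2. ∎

## 5. Groups of order divisible by $p^2$

Our first construction is a higher analogue of Swan's projective modules. It uses classes supported at the trivial character.

**Proposition 5.1.** *Let $H\le G$ and $r\ge0$. Suppose either that $H\cong C_{p^m}$ with $m\ge2$, and put $\kappa=(m-1)(r+1)$, or that $H\cong C_p^2$, and put $\kappa=1$. If $p^cU_{2r}(G)=0$, then $p^\kappa$ divides $p^cr!$.*

*Proof.* A hereditary order contains the central idempotents of its algebra [Re, §10]. So a hereditary order in a group algebra has a factor $\mathbb Z_p$ belonging to the trivial character. For $u\in\mathcal T_*(\mathbb Z_p)$, write $(u,0)$ for the class supported on this factor.

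*Step 1: a class for the group $P$ of order $p$.* Let $b$ generate $H_{2r}(B\tilde{\mathbb T};\mathbb Z)$. By Lemma 4.1(b), there is $w\in\mathcal T_{2r+1}(\mathbb Z_pP)$ with $\bar\tau_g(w)=r!\,b$ for all $g\ne1$. By averaging, we may take $w$ to be $\operatorname{Aut}(P)$-invariant. Its image $w'\in\mathcal T_{2r+1}(\mathbb Z_p[\zeta_p])$ is then Galois invariant.

By Lemma 2.3, transfer to $\mathbb Z_p$ followed by extension of scalars to $\mathbb Z_p[\zeta_p]$ is the sum of the Galois automorphisms. Subtract from $w$ the image of $\frac1{p-1}\operatorname{tr}(w')\in\mathcal T_{2r+1}(\mathbb Z_p)$. This does not change $\bar\tau_g$. We obtain a class $y\in\mathcal T_{2r+1}(\mathbb Z_pP)$ such that
$$\bar\tau_g(y)=r!\,b,\qquad y\mapsto(u,0)\in\mathcal T_{2r+1}(\mathbb Z_p\times\mathbb Z_p[\zeta_p])$$
for some $u$.

*Step 2: restriction to $H$.* By (2) and the hypothesis, some $y_G\in\mathcal T_{2r+1}(\mathbb Z_pG)$ maps to $p^c(u,0)\in\mathcal T_{2r+1}(\mathfrak M)$. Let $y_H$ be its restriction to $H$, and let $\mathfrak N$ be the maximal order of $\mathbb Q_pH$.

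The image of $y_H$ in $\mathcal T_{2r+1}(\mathfrak N)$ is $Q_*(y_G)$, where $Q=\mathbb Z_pG\otimes_{\mathbb Z_pH}\mathfrak N$. By Lemma 2.3, we may replace $Q$ by the $(\mathfrak M,\mathfrak N)$-bimodule $\mathfrak MQ\subset Q[1/p]$. Its summand at the trivial character of $G$ is the trivial bimodule $\mathbb Z_p$. So $y_H$ maps to $p^c(u,0)\in\mathcal T_{2r+1}(\mathfrak N)$.

*Step 3: projection to $P$.* Choose a surjection $\pi:H\to P$. The groups $U_*(H)$ and $U_*(P)$ are torsion, so a class is determined modulo torsion by its image in the maximal order. Hence, modulo torsion, $y_H$ is $\operatorname{Aut}(H)$-invariant and $\pi_*y_H=p^cy$.

Fix $g\neq1$ in $P$ and $h\in\pi^{-1}(g)$. The automorphisms of $H$ over $P$ permute $\pi^{-1}(g)$ transitively. Since the target $\Lambda b$ of $\bar\tau_g$ is torsion-free, (5) gives
$$p^cr!\,b=\bar\tau_g(\pi_*y_H)=|\ker\pi|\cdot\pi_*\bar\tau_h(y_H).$$
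This proves the claim for $H\cong C_p^2$.

If $H\cong C_{p^m}$, then $|\ker\pi|=p^{m-1}$. The last map $\pi_*$ is induced by the covering $\mathbb R/p^m\mathbb Z\to\mathbb R/p\mathbb Z$, so on $H_{2r}$ it is multiplication by $p^{(m-1)r}$. The claim follows in this case too. ∎

When the Sylow subgroup has exponent $p$, high degrees need different classes. We use the following theorem.

**Theorem (Fleischmann–Janiszczak–Lempken [FJL]).** *If $p$ divides $|G|$, there is $x\in G$ whose $p$-part does not lie in the commutator subgroup of $C_G(x)$.*

If the Sylow $p$-subgroup is abelian, the transfer shows that any element of order $p$ will do.

**Proposition 5.2.** *If $p$ divides $|G|$ and $G$ has no element of order $p^2$, then $U_{2r}(G)\ne0$ for all $r\ge p$.*

*Proof.* Take $x$ as in the theorem. Let $g$ be its $p$-part, and put $P=\langle g\rangle$ and $Z=\langle x\rangle=P\times C$. Since $G$ has no element of order $p^2$, the element $x$ is not a $p$-th power. For the same reason, there is a homomorphism $C_G(x)\to P$ sending $x$ to $g$.

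The composite
$$\mathcal L_xBZ\to\mathcal L_xBG\simeq\mathcal L_xBC_G(x)\to\mathcal L_gBP$$
is a $\mathbb T$-equivariant $p$-adic equivalence. So the target of $\tau_x$ for $Z$ injects into the target of $\tau_x$ for $G$.

By Lemma 4.1(a), there is $z\in\mathcal T_{2r}(\mathbb Z_pZ)$ with $\tau_x(z)\ne0$ and $\tau_{x'}(z)=0$ for all other $x'\in Z$ of order divisible by $p$. By (5), the image of $z$ in $\mathcal T_{2r}(\mathbb Z_pG)$ is nonzero. By Lemma 4.1(d), it maps to zero in $\mathcal T_{2r}(\mathfrak M)$. Now use (2). ∎

**Proof of Theorem A when $p^2$ divides $|G|$.** If $\tilde G$ has an element of order $p^2$, Proposition 5.1 with $c=0$ gives $U_{2r}(\tilde G)\neq0$ for all $r\ge 0$, since $v_p(r!)\le r$. Otherwise $\tilde G$ contains $C_p^2$. Then Proposition 5.1 covers $r<p$, and Proposition 5.2 covers $r\ge p$.

Proposition 3.2 now gives nonvanishing in every degree $n\geq0$. Negative degrees vanish by [FJ]. ∎

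**Proof of Theorem C.** Suppose $p^c$ kills the $p$-primary part of $NK_{2r}(\mathbb ZG)$ or of $NK_{2r+1}(\mathbb ZG)$. Then $p^cU_{2r}(G)=0$ by Proposition 3.2. Now apply Proposition 5.1. ∎

## 6. Sylow subgroups of order $p$

If $p\nmid|G|$, then $\mathbb Z_pG$ is regular and its Nil groups vanish. To finish the proof of Theorem A, assume that a Sylow subgroup $P$ has order $p$, and that $n\ge0$.

Write $G_0=N_G(P)=P\rtimes D$, where $p\nmid|D|$. Changing $\alpha$ by an inner automorphism changes neither $\Gamma$ nor the Nil groups. By the theorems of Sylow and Schur–Zassenhaus, we may therefore assume that $\alpha$ preserves $P$ and $D$. Then $W=D\rtimes_\alpha\mathbb Z$.

### Reduction to the normalizer

The next lemma is a form of the Green correspondence.

**Lemma 6.1.** $NK_n(\mathbb Z_pG_0,\alpha)\cong NK_n(\mathbb Z_pG,\alpha)$.

*Proof.* Let $A_1,A_2\in\{\mathbb Z_pG_0,\mathbb Z_pG\}$, and put $S_i=(A_i)_\alpha[t]$. Let $Q$ be an $(A_1,A_2)$-bimodule with a compatible action of $\alpha$, finitely generated and projective on each side. The bimodule $Q[t]$ induces a map of Nil groups, which is additive in $Q$.

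We claim that this map is zero if $Q$ is projective as a bimodule. Let $Y$ be a finitely generated $S_1$-module. As an $A_2$-module, $Y\otimes_{S_1}Q[t]=Y\otimes_{A_1}Q$ is a summand of a sum of copies of $Y\otimes_{\mathbb Z_p}A_2$. So it has projective dimension at most one over $A_2$, and hence at most two over $S_2$.

The map therefore factors through the $G$-theory group $G_n(S_1)$. Derived reduction modulo $t$ is an isomorphism $G_n(S_1)\cong G_n(A_1)$ [Q, §6], so the Nil group maps to zero in $G_n(S_1)$. This proves the claim.

The two composites of induction and restriction are given by the $G_0$-bimodule $\mathbb Z_pG$ and the $G$-bimodule $\mathbb Z_p[G\times_{G_0}G]$. Distinct conjugates of $P$ intersect trivially. Hence $P\times P$ acts freely on the complement of $G_0$ in both $G$ and $G\times_{G_0}G$.

It follows that $\mathbb Z_pG/\mathbb Z_pG_0$ and the kernel of $\mathbb Z_p[G\times_{G_0}G]\to\mathbb Z_pG$ are projective over $\mathbb Z_p[P\times P]$. They are therefore projective bimodules. By the claim, both composites induce the identity on Nil groups. ∎

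We now assume $G=P\rtimes D$. This does not change $e$.

### Vanishing for $n<2e$

Consider Rim's Milnor square, crossed with $W$:
$$\begin{matrix}\mathbb Z_p[P\rtimes W]&\to&B=\mathbb Z_p[\zeta_p]\rtimes W\\ \downarrow&&\downarrow\\ \mathbb Z_pW&\to&R_0=\mathbb F_pW.\end{matrix}$$
The three corners other than the first are twisted Laurent extensions of regular rings. So $NK(\mathbb Z_pG,\alpha)$ is a summand of the total fibre of $K$-theory on this square.

By the main theorem of [LT], this total fibre is $\Omega\operatorname{fib}(K(\mathcal R)\to K(R_0))$. Here $\mathcal R$ is a ring spectrum whose underlying $(\mathbb Z_pW,B)$-bimodule is the derived tensor product $\mathbb Z_pW\otimes_{\mathbb Z_p[P\rtimes W]}B$. The homotopy groups of the fibre have finite $p$-power exponent [LT, Theorem C]. By the Dundas–Goodwillie–McCarthy theorem, it suffices to show that
$$\operatorname{fib}\big(TC(\mathcal R)\to TC(R_0)\big)\ \text{ is $(2e+1)$-connective.}\tag{7}$$

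We have $\pi_i\mathcal R=H_i(P;B)$. Use the norm sequence
$$0\to\mathbb Z_pW\to\mathbb Z_p[P\rtimes W]\to B\to0.$$
It shows that the odd homotopy groups vanish and that $\pi_0\mathcal R=R_0$. For $w\ge1$ it gives
$$\pi_{2w}\mathcal R\cong H_{2w-1}(P;\mathbb Z_p)\otimes\mathbb Z_pW=R_0(\theta^w).$$
This denotes the bimodule $R_0$ with its left action twisted by $\theta^w$.

The filtration $\tau_{\ge2w}\mathcal R$ induces a filtration $F^w$ of $THH(\mathcal R)$ by cyclotomic spectra [AMMN, §3 and Appendix A]. The term $F^w$ is $2w$-connective, and $F^0/F^1=THH(R_0)$. The Frobenius multiplies filtration by $p$, so it is zero on $\operatorname{gr}^w$ for $w\ge1$.

The spectrum $\operatorname{gr}^w$ is the weight $w$ part of $THH$ of the associated graded ring. By the bar resolution relative to $R_0$, it is a colimit of sums of copies of $\Sigma^{2w}THH(R_0;R_0(\theta^w))$. Moreover,
$$THH_*(R_0;R_0(\theta^w))\cong THH_*(\mathbb F_p)\otimes\bigoplus_{[\delta]\subset W}H_*(C_W(\delta);\mathbb F_p(\theta^w)).$$

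For $1\le w<e$, the character $\theta^w$ is nontrivial on every $C_W(\delta)$. Each such centralizer has a finite normal subgroup of order prime to $p$ with quotient $\mathbb Z$. Its homology with coefficients in a nontrivial character is therefore zero. Hence $F^1\simeq F^e$.

Finally, $TC(F^{e+1})$ is $(2e+1)$-connective by (T1). So is $TC(\operatorname{gr}^e)=\Sigma(\operatorname{gr}^e)_{h\mathbb T}$. This proves (7).

### Nonvanishing for $n\ge2e$

By Propositions 3.2 and 5.2, it remains to show that $U_{2r}(\tilde G)\ne0$ for $e\le r<p$.

Write $\tilde G=P\rtimes\tilde D$, where $\tilde D=D\rtimes\mathbb Z/d$. Put $C=\ker(\theta|\tilde D)$ and $R=\mathbb Z_pC$. Lift $\theta$ to a character with values in $\mu_{p-1}\subset\mathbb Z_p^\times$.

We claim that $\theta^{-e}$ occurs in the permutation representation of $\tilde D$ on the conjugacy classes of $C$. Let $\bar W=D\rtimes\langle\alpha\rangle$, a finite quotient of $W$ containing $\tilde D$. The group $\bar W/C$ embeds in $\mathbb F_p^\times\times\mathbb Z/p^a$, so it is cyclic.

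Commutators of $W$ lie in $D$, so centralizers in $W$ map onto centralizers in $\bar W$. Thus $\theta^e$ is trivial on some centralizer in $\bar W$. It therefore occurs in the conjugation representation $\bigoplus_{\chi}\chi\otimes\bar\chi$, and $\chi\theta^e=\chi$ for some irreducible character $\chi$ of $\bar W$.

Let $\psi$ be an irreducible constituent of $\chi|C$, with inertia group $I$. Since $I/C$ is cyclic, the Clifford correspondent $\hat\psi$ of $\chi$ extends $\psi$. It satisfies $\hat\psi\theta^e=\hat\psi$, so $\theta^e|I=1$ by Gallagher's theorem. Hence $\theta^{\pm e}$ occur in the span of the central idempotents of the conjugates of $\psi$. This span lies in the centre of the group algebra of $C$, which is the permutation representation in question. The claim follows.

Apply Lemma 2.1(b) to the $\theta^{-e}$-isotypic summand of $THH(R)$. It shows that the $\theta^{-e}$-eigenspace of the free module $\mathcal T_{2(r-e)+1}(R)$ is nonzero.

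The Atiyah–Hirzebruch spectral sequence of $\mathcal T(R)\otimes BP_+$ collapses, because its reduced part lies in even degrees. So $\pi_{2r}(\mathcal T(R)\otimes BP_+)$ has the subquotient
$$\mathcal T_{2(r-e)+1}(R)\otimes H_{2e-1}(P;\mathbb Z).$$
The group $\tilde D$ acts on the second factor by $\theta^e$, so this subquotient has nonzero invariants. Taking $\tilde D$-invariants is exact. By Lemma 4.1(c), we obtain a nonzero $\tilde D$-invariant class $z\in\mathcal T_{2r}(R[P])$.

Inducing $z$ to $\tilde G$ and restricting back gives $[\tilde D:C]\,z\ne0$. So the induced class is nonzero. It maps to zero in the hereditary order, by Lemma 4.1(d). Hence $U_{2r}(\tilde G)\ne0$ by (2). This completes the proof of Theorem A. ∎

## 7. Hyperbolic groups and sphere braid groups

Let $\Delta$ be an infinite virtually cyclic group, with maximal finite normal subgroup $F$. Then $\Delta/F$ is infinite cyclic or infinite dihedral. The preimage of its translation subgroup has the form $F\rtimes_\alpha\mathbb Z$.

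The *Nil term* $H_i^\Delta(\mathrm{pt},\underline E\Delta;\mathbf K_{\mathbb Z})$ is a sum of one or two copies of $NK_i(\mathbb ZF,\alpha)$ [DKR]. A finite subgroup of $\Delta$ lies in $F$ if and only if it commutes with an element of $\Delta$ of infinite order.

**Proof of Corollary D.** By [BLR] and [LR], $K_i(\mathbb Z\Pi)$ is the direct sum of $H_i^\Pi(\underline E\Pi;\mathbf K_{\mathbb Z})$ and the Nil terms of the conjugacy classes of maximal infinite virtually cyclic subgroups. The first summand is finitely generated, by [Ku] and the existence of a cocompact $\underline E\Pi$.

Every infinite subgroup of $\Pi$ contains an element of infinite order, and every infinite virtually cyclic subgroup lies in a maximal one. So the finite subgroups with infinite centralizer are exactly the subgroups of the groups $F$ that occur.

Nonzero Nil groups are infinitely generated, and $\operatorname{Wh}(\Pi)$ is the quotient of $K_1(\mathbb Z\Pi)$ by a finitely generated group. Both statements now follow from Theorem A. ∎

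**Proof of Corollary E.** The group $B=B_n(S^2)$ is a central extension by $C_2$ of the mapping class group of the sphere with $n$ marked points. It satisfies the Farrell–Jones conjecture [JS] and has a cocompact $\underline EB$ [Mi]. By [Ba], $K_i(\mathbb ZB)$ is the sum of a finitely generated group and
$$\mathcal N_i=H_i^B(E_{\mathcal{VC}}B,\underline EB;\mathbf K_{\mathbb Z}).$$

We use two properties of $\mathcal N_i$. First, the commensurator of an infinite cyclic group generated by a pseudo-Anosov element is virtually cyclic. Its Nil term is therefore a summand of $\mathcal N_i$ [LW, Theorem 2.3]. Second, $(\mathcal N_i)_{(p)}=0$ if the Nil terms of all virtually cyclic subgroups vanish $p$-locally in degrees $\le i$. This follows by induction over the cells of $E_{\mathcal{VC}}B$.

Finite subgroups of the mapping class group are rotation groups, so their Sylow subgroups at odd primes are cyclic. A rotation of order $m$ has $\epsilon\in\{0,1,2\}$ marked poles and $k=(n-\epsilon)/m$ free orbits of marked points.

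If $k=1$, the rotation fixes a single point of Teichmüller space, so its centralizer is finite. With the second property and Theorem A, this proves the "only if" statement.

If $k\ge2$, the quotient sphere has $k+2\ge4$ distinguished points. Its pure pseudo-Anosov classes lift to pseudo-Anosov classes commuting with the rotation. So some pseudo-Anosov commensurator has $|F|$ divisible by $2m$. Taking $m=2$ or $m=p^2$, Theorem A(1) proves the statement for the prime $2$ and the remaining statement for $i\le1$.

It remains to treat $i\ge2$, where $n-\epsilon=pk$ with $p$ odd and $k\ge2$. View $B$ as the orbifold fundamental group of the space of $n$-point subsets of $\mathbb{CP}^1$ modulo $SL_2(\mathbb C)$. Let $\gamma\in B$ be the element of order $2pk$ that rotates a regular $pk$-gon, and let $P\le\langle\gamma\rangle$ have order $p$.

Then $N_B(P)$ is the orbifold fundamental group of the $P$-invariant subsets modulo the monomial matrices in $SL_2(\mathbb C)$. Taking the product of the nonpolar points gives an equivariant map to $\mathbb C^\times$. The monomial matrices act transitively on this target, with stabilizer the dicyclic group $\operatorname{Dic}_{4pk}$. We obtain a homomorphism
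$$\nu:N_B(P)\to\operatorname{Dic}_{4pk}$$
that maps $\langle\gamma\rangle$ isomorphically onto the cyclic subgroup of index two.

The group $N_B(P)$ contains independent pseudo-Anosov elements. By the usual ping-pong argument, every coset of its finite-index subgroup $\ker\nu$ contains a pseudo-Anosov element. Choose one, $\delta$, with $\nu(\delta)=\nu(\gamma)$. Then $\delta$ centralizes $P$.

Since $k\ge2$, the image of $\delta$ in $\operatorname{Dic}_{4pk}/P=\operatorname{Dic}_{4k}$ generates its own centralizer. So every element of $N_B(P)$ that commutes with $\delta$ modulo $P$ acts trivially on $P$.

Thus, for the commensurator of $\langle\delta\rangle$, either $p^2$ divides $|F|$, or $P$ is a Sylow subgroup of $F$ and $e=1$. In both cases Theorem A shows that its Nil term has infinite $p$-primary part for every $i\ge2$. ∎

## References

[AMMN] B. Antieau, A. Mathew, M. Morrow, T. Nikolaus, *On the Beilinson fiber square*, Duke Math. J. 171 (2022).

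[Ba] A. Bartels, *On the domain of the assembly map in algebraic K-theory*, Algebr. Geom. Topol. 3 (2003).

[BHM] M. Bökstedt, W.-C. Hsiang, I. Madsen, *The cyclotomic trace and algebraic K-theory of spaces*, Invent. Math. 111 (1993).

[BLR] A. Bartels, W. Lück, H. Reich, *The K-theoretic Farrell–Jones conjecture for hyperbolic groups*, Invent. Math. 172 (2008).

[CMM] D. Clausen, A. Mathew, M. Morrow, *K-theory and topological cyclic homology of henselian pairs*, J. Amer. Math. Soc. 34 (2021).

[CPT] T. Chinburg, G. Pappas, M. J. Taylor, with an appendix by M. Morrow, *The Nil K-groups of finite groups*, arXiv:2609.13908.

[DKR] J. Davis, Q. Khan, A. Ranicki, *Algebraic K-theory over the infinite dihedral group: an algebraic approach*, Algebr. Geom. Topol. 11 (2011).

[FJ] F. T. Farrell, L. E. Jones, *The lower algebraic K-theory of virtually infinite cyclic groups*, K-Theory 9 (1995).

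[FJL] P. Fleischmann, I. Janiszczak, W. Lempken, *Finite groups have local non-Schur centralizers*, Manuscripta Math. 80 (1993).

[GJM] J. Guaschi, D. Juan-Pineda, S. Millán-López, *The lower algebraic K-theory of virtually cyclic subgroups of the braid groups of the sphere and of $\mathbb Z[B_4(S^2)]$*, arXiv:1209.4791.

[Ha] D. Harmon, *$NK_1$ of finite groups*, Proc. Amer. Math. Soc. 100 (1987).

[HL] I. Hambleton, W. Lück, *Induction and computation of Bass Nil groups for finite groups*, Pure Appl. Math. Q. 8 (2012).

[HM] L. Hesselholt, I. Madsen, *On the K-theory of finite algebras over Witt vectors of perfect fields*, Topology 36 (1997).

[JR] D. Juan-Pineda, R. Ramos, *On the vanishing of twisted Nil groups*, J. K-Theory 3 (2009).

[JS] D. Juan-Pineda, L. J. Sánchez Saldaña, *The K and L theoretic Farrell–Jones isomorphism conjecture for braid groups*, arXiv:1511.02737.

[KT] A. Kuku, G. Tang, *Higher K-theory of group-rings of virtually infinite cyclic groups*, Math. Ann. 325 (2003).

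[Ku] A. Kuku, *$K_n$, $SK_n$ of integral group-rings and orders*, Contemp. Math. 55 (1986).

[LPW] J.-F. Lafont, S. Prassidis, K. Wang, *Revisiting Farrell's nonfiniteness of Nil*, Ann. K-Theory 1 (2016).

[LR] W. Lück, D. Rosenthal, *On the K- and L-theory of hyperbolic and virtually finitely generated abelian groups*, Forum Math. 26 (2014).

[LS] W. Lück, W. Steimle, *A twisted Bass–Heller–Swan decomposition for the algebraic K-theory of additive categories*, Forum Math. 28 (2016).

[LT] M. Land, G. Tamme, *On the K-theory of pullbacks*, Ann. of Math. 190 (2019).

[LW] W. Lück, M. Weiermann, *On the classifying space of the family of virtually cyclic subgroups*, Pure Appl. Math. Q. 8 (2012).

[Ma] R. Martin, *Nilgroups of finite abelian groups*, thesis, Columbia University, 1975.

[Mi] G. Mislin, *Classifying spaces for proper actions of mapping class groups*, Münster J. Math. 3 (2010).

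[Ni] J. Nicholson, *Simple homotopy types of manifolds with abelian fundamental group*, arXiv:2612.00122.

[NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).

[Q] D. Quillen, *Higher algebraic K-theory I*, Lecture Notes in Math. 341, 1973.

[Re] I. Reiner, *Maximal Orders*, Academic Press, 1975.

[W1] C. Weibel, *$NK_0$ and $NK_1$ of the groups $C_4$ and $D_4$*, Comment. Math. Helv. 84 (2009).

[W2] C. Weibel, *The K-book*, Amer. Math. Soc., 2013.
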